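\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\A}{{\bf A}}
\newcommand{\wG}{\widetilde{G}}
\newcommand{\wf}{\widetilde{f}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{The Shimura Lift for Covering Groups of $GL_r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the global Shimura lift for the $n$ fold Kazhdan--Patterson covers of $GL_r$ over a number field, for all $r$ and $n$. We determine its fibers and its image, and prove multiplicity one for genuine cusp forms. It follows that for $r\ge 2$ the standard $L$ function of a genuine cuspidal representation is entire and has a functional equation.
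\end{abstract}

\maketitle

\section{Introduction}
Let $n\ge 2$, let $F$ be a number field containing the group $\mu_n$ of all $n$-th roots of unity, and let $\A$ be its adele ring. We write $GL_r^{(n)}(\A)$ for the $n$ fold cover of \cite{K-P1}, with any twisting parameter $c$. Representations of covering groups are genuine with respect to a fixed embedding $\mu_n\subset{\bf C}^*$. Cuspidal representations are irreducible and unitary.

Let $\pi$ be a cuspidal representation of $GL_r^{(n)}(\A)$. At a finite place $v\nmid n$ where $\pi_v$ is unramified and attached to characters $\chi_1,\ldots,\chi_r$, its parameter is the conjugacy class $t_v(\pi)=\text{diag}(\chi_1^n(p),\ldots,\chi_r^n(p))$. Here $p$ is a uniformizer, and $q_v=|p|^{-1}$. The standard partial $L$ function is
$$L^S(s,\pi)=\prod_{v\notin S}\det(1-t_v(\pi)q_v^{-s})^{-1}.$$

Ginzburg \cite{G1}, completing the work of Bump and Friedberg \cite{B-F}, continued this function meromorphically. His theorem allows a pole at $s=1$ when $r=n$, which he expected not to occur. Gao \cite{Ga} obtained meromorphic continuation of tensor product $L$ functions from Eisenstein series. Integrals for these $L$ functions, conditional in general, are given in \cite{G2} and \cite{Kap}. The latter also proves a functional equation for the standard $L$ function of a related cover.

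Behind these results is the conjecture that the classes $t_v(\pi)$ are the Satake parameters of an automorphic representation of $GL_r(\A)$, the Shimura lift of $\pi$. Flicker \cite{F1} proved it for $r=2$. Following \cite{K-P2}, Flicker and Kazhdan \cite{F-K} obtained a lift in higher rank under local conditions on $\pi$ which permit the use of a simple trace formula. Mezo \cite{Me} compared the invariant trace formulas under a coprimality assumption on $n$. The general case has remained open; see the introduction of \cite{F-O}.

In this paper we prove the conjecture. There are two main steps. In Section \ref{eis} we use Eisenstein series on $GL_{r+r'}^{(n)}$ and Landau's lemma to show that a cuspidal representation is determined by its parameters up to a twist. In Section \ref{trace} we compare trace formulas for test functions which meet only elliptic rational classes. The use of functions supported on very regular split elements to simplify the trace formula comes from \cite{F-K} and \cite{F2}. We force ellipticity by means of an auxiliary Hecke character. This leaves the archimedean test function free, so the discrete spectrum can be separated as in \cite{A-C}, and no weighted orbital integral has to be compared.

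To state the result, let $\tau$ be a cuspidal representation of $GL_m(\A)$. Let $\Delta(\tau,k)$ be the Speh representation of $GL_{mk}(\A)$ with cuspidal support $\tau|\det|^{(k+1)/2-j}$, $1\le j\le k$. These representations exhaust the discrete spectrum \cite{M-W1}. Each $\tau_v$ is induced from essentially square integrable representations $\sigma_{v,i}$. For such a representation $\sigma$, put $k(\sigma)=1$ if its central character is trivial on $\mu_n$. Otherwise, put $k(\sigma)=n$ if $v$ is archimedean. If $v$ is finite, $\sigma$ is a generalized Steinberg representation attached to a supercuspidal $\rho$, and we let $k(\sigma)$ be the order of the central character of $\rho$ restricted to $\mu_n$. Define a divisor of $n$ by
$$k(\tau)=\text{lcm}_{v,i}\ k(\sigma_{v,i}).$$

\begin{theorem}\label{main}
Let $r\ge 1$ and $n\ge 2$.

{\rm (a)} The cuspidal spectrum of $GL_r^{(n)}(\A)$ satisfies multiplicity one and strong multiplicity one.

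{\rm (b)} For every cuspidal representation $\pi$ of $GL_r^{(n)}(\A)$ there is a unique representation $\Sh(\pi)$ in the discrete spectrum of $GL_r(\A)$ with the following property. At each finite $v\nmid n$ where $\pi$ is unramified, $\Sh(\pi)$ is unramified with Satake parameter $t_v(\pi)$. Moreover, the character identity \eqref{charid} holds at every place.

{\rm (c)} We have $\Sh(\pi)=\Sh(\pi')$ if and only if $\pi'=\pi\otimes\chi$ for a Hecke character $\chi$ with $\chi^n=1$.

{\rm (d)} The image of $\Sh$ is the set of all $\Delta(\tau,k(\tau))$, where $\tau$ is a cuspidal representation of some $GL_m(\A)$ and $mk(\tau)=r$.
\end{theorem}

The shape of (d) is that of Badulescu's theorem for inner forms \cite{Ba}. For $L$ functions we obtain the following, which includes the statement expected in \cite{G1}.

\begin{theorem}\label{lfun}
Let $\Sh(\pi)=\Delta(\tau,k)$. Let $S$ be any finite set which contains the archimedean places, the divisors of $n$ and the ramified places of the representations involved.

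{\rm (a)} If $r\ge 2$, then $L^S(s,\pi)$ is entire. Its completion $L(s,\Sh(\pi))$ is entire, bounded in vertical strips, and satisfies the standard functional equation.

{\rm (b)} If $\tau'$ is a cuspidal representation of any $GL_{m'}(\A)$, then $L^S(s,\pi\times\overline{\tau'})$ is entire unless $\tau'=\tau\otimes|\det|^{it}$ with $t$ real.

{\rm (c)} If $\pi'$ is a cuspidal representation of $GL_{r'}^{(n)}(\A)$, then $L^S(s,\pi\times\overline{\pi'})$ is entire unless $r'=r$ and $\pi'=\pi\otimes\chi$ with $\chi^n=|\cdot|^{it}$.
\end{theorem}

When $k(\tau)=n$, Theorem \ref{main} gives the cuspidal representation of $GL_{mn}^{(n)}(\A)$ predicted by Suzuki (see \cite[Section 5.1]{G2}). For prime $n$ this happens exactly when $\tau$ is not itself a lift. We do not treat function fields, which \cite{G1} allows, nor the residual spectrum of the cover.

\section{The covering group}\label{cover}
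We refer to \cite{K-P1} and \cite{B-L-S} for the structure of the cover. Write $G=GL_r$, let $\wG$ be its cover, and let $T_0$ be the diagonal torus. Denote the $n$-th Hilbert symbol by $(\ ,\ )$. For $n$ even, denote the quadratic symbol by $\{\ ,\ \}$. Over a local field there is a section $\bf s$ on $T_0$ with
$${\bf s}(x){\bf s}(y)={\bf s}(xy)(\det x,\det y)^c\prod_{i<j}(x_i,y_j).$$
If $T=E^*$ is a maximal torus, with $E$ an \'etale algebra, the commutator of lifts of $x,y\in T$ is
\begin{equation}\label{comm}
[x,y]=(\det x,\det y)^{1+2c}(x,y)_E^{-1}.
\end{equation}
The diagonal blocks of a Levi subgroup carry covers of the same type, compatibly with $\bf s$ and with the rational points. Elements $g,h$ of different blocks have commutator $(\det g,\det h)^{1+2c}$. A scalar $z$ satisfies $[z,g]=(z,\det g)^{r(1+2c)-1}$.

Let $\wG^\flat$ be the open subgroup on which the determinant is an $n$-th power. By \eqref{comm}, an element of $\wG^\flat$ lying over $\gamma\in T$ centralizes $\widetilde T$ if and only if $\gamma\in T^n$. At finite $v\nmid n$, let $\kappa$ be the standard splitting over $K=GL_r(\cO)$.

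Globally, let $A$ be the group of positive real scalars at infinity, lifted to $\wG$. We have $t_v(\pi\otimes\chi)=\chi_v(p)^nt_v(\pi)$. After a twist we may, and will, assume that all cuspidal representations are trivial on $A$.

Call a finite set of places $S$ \emph{large} if it contains the archimedean places, the divisors of $n$, and generators of the class group. Put $Y_S=\A^{*n}\prod_{v\notin S}\cO_v^*$. For large $S$,
\begin{equation}\label{kummer}
F^*\cap Y_S=F^{*n}.
\end{equation}
Indeed, for $x$ in the left side, the abelian extension $F(x^{1/n})$ is everywhere unramified and is split at $S$.

Suppose that $\pi'$ is a constituent of a representation induced from a twist of a cuspidal representation of a Levi subgroup with blocks of sizes $r_i$. Then there are cuspidal representations $\rho_i$ of $GL_{r_i}^{(n)}(\A)$ and complex numbers $z_i$ such that for almost all $v$,
\begin{equation}\label{support}
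t_v(\pi')=\bigoplus_i q_v^{-z_i}t_v(\rho_i).
\end{equation}
To see this, take a form in the inducing representation which is nonzero at the identity, and restrict it to each block. The restriction is a cusp form. For almost all $v$ it is an eigenfunction of the Hecke operators attached to the elements ${\bf s}(p^{n\lambda})$ of that block.

\subsection{The norm map}
The norm map and its sign correction go back to \cite{K-P2} and \cite{F-K}; see also \cite{Z}. Work over a local field. Call $\delta\in G$ \emph{$n$-regular} if $\delta^n$ is regular semisimple. Let $\Lambda$ be the \'etale algebra whose geometric points are the unordered pairs of eigenvalues $\delta_i,\delta_j$ of $\delta$. Put $u(\delta)=1$ for $n$ odd, and
$$u(\delta)=\{\det\delta,-1\}^c\,\{\delta_i+\delta_j,-\delta_i\delta_j\}_\Lambda$$
for $n$ even. Define $\delta^*=u(\delta)\widetilde\delta^{\,n}$, where $\widetilde\delta$ is any lift of $\delta$. The map $\delta\mapsto\delta^*$ is continuous and commutes with conjugation.

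\begin{lemma}\label{norm}
{\rm (a)} If $\delta=\text{\rm diag}(\delta',\delta'')$, then $\delta^*=\delta'^*\delta''^*$. For $x\in T_0$ we have $x^*={\bf s}(x^n)$.

{\rm (b)} The element $\delta^*$ depends only on $\delta^n$.

{\rm (c)} If $\delta$ is rational, the product of the local elements $\delta^*$ is the rational element $\delta^n$ of the adelic cover.
\end{lemma}
\begin{proof}
We use $(xy)^n=x^ny^n[y,x]^{n(n-1)/2}$. For $n$ odd the last factor is trivial and everything follows. Let $n$ be even.

In (a) the last factor is $\{\det\delta',\det\delta''\}$. Since $\{a+b,-ab\}=\{a,b\}$, the mixed pairs contribute to $u(\delta)$ the factor $\{\delta',\delta''\}_{E'\otimes E''}=\{\det\delta',\det\delta''\}$, and the two factors cancel. The formula on $T_0$ reduces to $r=1$, where ${\bf s}(x)^n={\bf s}(x^n)\{x,-1\}^c$.

For (b) we may assume by (a) that $\delta$ is elliptic. We must then compare $\delta$ with $\zeta\delta$ for a scalar $\zeta\in\mu_n$. Both $(\widetilde\zeta\widetilde\delta)^n\widetilde\delta^{-n}$ and $u(\zeta\delta)/u(\delta)$ equal $\{\zeta,-1\}^{rc+r(r-1)/2}\{\zeta,\det\delta\}^{r-1}$.

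Part (c) is the product formula in $F$ and in $\Lambda$.
\end{proof}

\section{Eisenstein series and multiplicity one}\label{eis}
For cuspidal $\pi$ and $\pi'$, let $L^S(s,\pi\times\overline{\pi'})$ be the Euler product attached to $t_v(\pi)\otimes\overline{t_v(\pi')}$. By unitarity $\overline{t_v(\pi')}$ is conjugate to $t_v(\pi')^{-1}$, and the product converges in a right half plane. The first proposition is an application of Langlands' constant term method, developed for covers in \cite{Ga}.

\begin{proposition}\label{const}
Let $\pi$ and $\pi'$ be cuspidal representations of $GL_r^{(n)}(\A)$ and $GL_{r'}^{(n)}(\A)$, realized in spaces of cusp forms $V$ and $V'$. For all sufficiently large $S$, the function $L(s)=L^S(s,\pi\times\overline{\pi'})$ is meromorphic, and the poles of $L(s)/L(s+1)$ in $\text{\rm Re}(s)>0$ are simple. If $L(s)$ has a pole in $\text{\rm Re}(s)>0$, then $r=r'$ and $V'$ is not orthogonal to $V\otimes\chi$ for some $\chi$ with $\chi^n=1$.
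\end{proposition}
\begin{proof}
Let $M=GL_r\times GL_{r'}\subset GL_{r+r'}$, and fix a large $S$. Define $\vartheta$ on $\A^*\times\A^*$ by $\vartheta(a,\beta y)=(\beta,a)^{-1-2c}$ for $\beta\in F^*$ and $y\in Y_S$, and by zero elsewhere. This is well defined by \eqref{kummer}. Choose $\phi\in V$ and $\phi'\in V'$ nonzero at the identity, and put
$$\varphi(gg')=\phi(g)\phi'(g')\vartheta(\det g,\det g').$$
The commutator formula for the two blocks shows that $\varphi$ is left invariant under $M(F)$. Thus it is a nonzero cusp form on $\widetilde M(\A)$. Let $\Sigma$ be an irreducible summand of the space which it generates.

Since $\vartheta$ is invariant under $n$-th powers, the parameter of $\Sigma_v$ is $(t_v(\pi),t_v(\pi'))$ for almost all $v$. A locally constant function on the compact group $\A^*/F^*\A^{*n}$ is a finite sum of characters. Hence every right translate of $\varphi$ restricts on the first block to an element of $\sum_{\chi^n=1}V\otimes\chi$, and on the second block to an element of $\sum_{\chi^n=1}V'\otimes\chi$.

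Let $M(s)$ be the global intertwining operator on the representation induced from $\Sigma\otimes|\det g|^{s/2n}|\det g'|^{-s/2n}$. It is meromorphic, and its poles in $\text{Re}(s)>0$ are simple \cite[IV.3]{M-W2}. Enlarge $S$ so that $\Sigma$ is unramified with the above parameters outside $S$. By the Gindikin--Karpelevich formula \cite{K-P1}, \cite{Ga}, the places outside $S$ contribute the factor $L(s)/L(s+1)$. The local operators are meromorphic, and none of them vanishes identically at any point $s$, as one sees from sections supported in the open cell. So $L(s)/L(s+1)$ is meromorphic, and its order of pole at any point is at most that of $M(s)$. This proves the first assertions.

Suppose that $r\ne r'$, or that $V'$ is orthogonal to all the $V\otimes\chi$. In the second case, integration over the first block shows that $\Sigma$ is orthogonal to its conjugate under the interchange of the blocks. In both cases the cross terms in the Maass--Selberg formula for a truncated Eisenstein series vanish \cite[IV.3]{M-W2}. Positivity of its norm then gives $\|M(s)\Phi\|\le e^{C\text{Re}(s)}\|\Phi\|$ for $\text{Re}(s)>0$ away from the poles. So there are no poles in this half plane. Moving to the left from the region of convergence, the same follows for $L(s)$.
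\end{proof}

Let $\Psi$ be a finite cyclic group of Hecke characters, of order prime to $n$. Let $N_v$ be the order of its restriction to $F_v^*$. The next argument is modelled on \cite[Chapter 3, Section 3]{A-C}, with Landau's lemma in place of the pole at $s=1$.

\begin{proposition}\label{rigid}
Let $\pi$ be a cuspidal representation of $\wG(\A)$ with space $V$. Let $\pi'$ be an automorphic representation of $\wG(\A)$, trivial on $A$, with $t_v(\pi')^{N_v}=t_v(\pi)^{N_v}$ for almost all $v$. Then $\pi'$ is not a constituent of a representation induced from a twist of a cuspidal representation of a proper Levi subgroup. If $\pi'$ is cuspidal with space $V'$, then $V'$ is not orthogonal to $V\otimes\chi$ for some $\chi$ with $\chi^n\in\Psi$.
\end{proposition}
\begin{proof}
Put $b_v=t_v(\pi)^{N_v}$. Since $\psi\mapsto\psi^n$ permutes $\Psi$,
$$Z(s)=\prod_{\psi\in\Psi}L^S(s,\pi\times\overline{\pi\otimes\psi})=\prod_{v\notin S}\det(1-b_v\otimes\overline{b_v}\,q_v^{-N_vs})^{-|\Psi|/N_v}.$$
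By Cauchy's identity this Dirichlet series has nonnegative coefficients, and the coefficient of $q_v^{-rN_vs}$ in the factor at $v$ is at least $|\det b_v|^2=1$. The places with $N_v=1$ have positive density, so the abscissa of convergence $s_0$ is at least $1/r$. For $S$ large enough $Z$ is meromorphic, so by Landau's lemma it has a pole at $s_0$. Each Euler factor converges for $s>s_0$. Hence the eigenvalues of $t_v(\pi)$, and those of $t_v(\pi')$, have absolute value at most $q_v^{s_0/2}$.

Write $t_v(\pi')$ as in \eqref{support}. Since $|\det t_v(\rho_i)|=1$, we get $\text{Re}(z_i)\ge -s_0/2$. By hypothesis,
$$Z(s)=\prod_{i}\prod_{\psi\in\Psi}L^S(s+\overline{z_i},\pi\times\overline{\rho_i\otimes\psi}).$$
One of these factors has a pole at $s_0$, and $\text{Re}(s_0+\overline{z_i})\ge s_0/2>0$. Both assertions now follow from Proposition \ref{const}.
\end{proof}

\begin{corollary}\label{mult}
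Theorem \ref{main}(a) holds. If $\pi$ and $\pi'$ are cuspidal and $t_v(\pi)=t_v(\pi')$ for almost all $v$, then $\pi'=\pi\otimes\chi$ with $\chi^n=1$.
\end{corollary}
\begin{proof}
Take $\Psi=1$. Then $V'$ is not orthogonal to some $V\otimes\chi$ with $\chi^n=1$, which gives the second statement.

Suppose also that $\pi_v\cong\pi'_v$ for almost all $v$. Put $h=r(1+2c)-1$ and $d=\gcd(n,h)$. The scalars $a^{n/d}$ lift to the center, so comparing central characters gives $\chi^{rn/d}=1$. As $\gcd(r,d)=1$, we have $\chi^{n/d}=1$. By Kummer theory and class field theory, $\chi=(z,\cdot)^h$ for some $z\in F^*$. For $\phi\in V$ we have $\phi(g)=\phi(zg)=\chi(\det g)\phi(gz)$, so $V\otimes\chi=V$.

Thus two irreducible spaces of cusp forms which are isomorphic at almost all places are never orthogonal. This proves both parts of Theorem \ref{main}(a).
\end{proof}

\section{Matching of orbital integrals}\label{local}
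In this section $F$ is a local field of characteristic zero. Test functions $\wf$ on $\wG$ are anti-genuine, and are integrated over $G$. Let $D$ be the Weyl discriminant. For regular $\gamma$ with centralizer $T$, put
$$F_f(\gamma)=|D(\gamma)|^{1/2}\int\limits_{T\backslash G}f(x^{-1}\gamma x)dx.$$
Define $F_{\wf}(\delta^*)$ in the same way and with the same measures. We say that $\wf$ and $f$ \emph{match} if $F_{\wf}(\delta^*)=F_f(\delta)$ for all $n$-regular $\delta$.

Characters $\Theta$ are locally integrable functions; for covers see \cite[II]{Li}. Let $T[n]$ be the $n$-torsion of $T$. For representations $\pi$ of $\wG$ and $\Pi$ of $G$, put
$$\Phi_\pi(\delta)=|D(\delta^n)|^{1/2}\Theta_\pi(\delta^*),\qquad \Phi_\Pi(\delta)=\sum_{\zeta\in T[n]}|D(\zeta\delta)|^{1/2}\Theta_\Pi(\zeta\delta).$$
The identity referred to in Theorem \ref{main}(b) is
\begin{equation}\label{charid}
\Phi_{\pi_v}=a_v\,\Phi_{\Sh(\pi)_v}\qquad\text{for a constant } a_v\ne0.
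\end{equation}

Suppose that $\wf$ is supported in $\wG^\flat$ and matches $f$. On $\wG^\flat$ the character $\Theta_\pi$ vanishes at regular elements which are not $n$-th powers. So the Weyl integration formula and Lemma \ref{norm}(b) give
\begin{equation}\label{weyl}
\tr\pi(\wf)=|n|^r\langle\Phi_\pi,F_f\rangle,\qquad \tr\Pi(f)=\langle\Phi_\Pi,F_f\rangle,
\end{equation}
where $\langle\Phi,\phi\rangle=\sum_T|W_T|^{-1}|T[n]|^{-1}\int_T\Phi\phi$. Since $\Theta_\pi$ does not vanish near the identity, $\Phi_\pi\ne0$.

Let $F$ be nonarchimedean. Let $\phi$ be a locally constant, compactly supported function on the $n$-regular classes, invariant under each $T[n]$. The map $T\backslash G\times T\to G$ is \'etale over the regular set. So there is a matching pair with $F_f=\phi$, where $f$ is supported on the classes $\delta$ in the support of $\phi$, and $\wf$ on the corresponding classes $\delta^n$. We call it a \emph{regular pair}.

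\subsection{A local computation}
In this subsection and the next, $F$ is nonarchimedean with $|n|=1$, and $K$ has volume one. Let $\widetilde 1_K$ be the anti-genuine function supported over $K$ and equal to one on $\kappa(K)$.

We use the fundamental lemma for automorphic induction \cite{W}; see also \cite{H-H}, and \cite{Ha} for small residue characteristic. Let $F_2/F_1$ be unramified of degree $e$, with Galois generator $\sigma$. Let $\omega$ be a character of $F_1^*$ whose kernel is the norm group. Embed $G_2=GL_h(F_2)$ in $G_1=GL_{eh}(F_1)$ so that the maximal compact subgroups, both of volume one, satisfy $K_2\subset K_1$. For $y\in K_2$ regular in $G_1$, the lemma states that
\begin{equation}\label{wald}
|D_{G_1}(y)|^{1/2}\int\limits_{T\backslash G_1}1_{K_1}(x^{-1}yx)\omega(\det x)dx=\varepsilon(y)\,F^{G_2}_{1_{K_2}}(y).
\end{equation}
Here $\varepsilon(y)=1$ for $e$ odd. For $e$ even, $\varepsilon(y)=(-1)^{\text{val}\,R(y)}$, where $R(y)$ is the resultant of the characteristic polynomial of $y$ over $F_2$ and its conjugate under $\sigma^{e/2}$.

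The reduction below to twisted orbital integrals is that of \cite{K-P2} and \cite{F-K}. We give it in order to check the sign for all $n$.

\begin{lemma}\label{unit}
The functions $\widetilde 1_K$ and $1_K$ match.
\end{lemma}
\begin{proof}
By parabolic descent and Lemma \ref{norm}(a), we may assume that $\delta$ generates a field $E$ of degree $r$. Both integrals vanish unless $\delta$ is a unit. Take $K$ to be the stabilizer of the lattice $\cO_E$. Write $\delta=\xi w$, where $\xi$ is a root of unity of order prime to the residue characteristic and $w$ is a principal unit. Put $F_1=F(\xi^n)$, $F_2=F(\xi)$ and $y=w^n$. Let $G_1$ and $G_2$ be the centralizers of $\xi^n$ and $\xi$.

A lattice is stable under $\delta$ if and only if it is an $\cO_{F_2}$-lattice stable under $y$. Also $|D(\delta)|=|D_{G_2}(y)|$. Hence $F_{1_K}(\delta)=F^{G_2}_{1_{K_2}}(y)$.

Similarly, the orbital integral of $\widetilde\delta^{\,n}=\kappa(\xi^n)\kappa(y)$ is supported on $G_1K$, and $|D(\delta^n)|=|D_{G_1}(y)|$. Let $x\in G_1$ with $x^{-1}yx\in K$. Then $x^{-1}\kappa(y)x=\kappa(x^{-1}yx)$, because a topologically unipotent element has only one topologically unipotent lift. The map $x\mapsto[\xi^n,x]$ is a character of $G_1$. By \eqref{comm} it equals $(\xi^n,\det_{F_1}x)_{F_1}^{-1}$, and the kernel of $(\xi^n,\cdot)_{F_1}$ is the group of norms from $F_2$. Thus $F_{\widetilde 1_K}(\widetilde\delta^{\,n})$ is the left side of \eqref{wald}.

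It remains to prove that $u(\delta)=\varepsilon(y)$. If $n$ is odd, so is $e$, and both signs are one. Let $n$ be even. The quadratic symbol of two units is trivial, so only the pairs with $\xi_j=-\xi_i$ contribute to $u(\delta)$. Such pairs exist exactly when $e$ is even, and then $\sigma^{e/2}\xi=-\xi$. They define a factor $\Lambda'$ of $\Lambda$ which is an algebra over $F_3=F(\xi^2)$. In $\Lambda'$, the element $-\delta_i\delta_j$ is $\xi^2$ times a principal unit. Hence
$$u(\delta)=\{N_{\Lambda'/F_3}(\delta_i+\delta_j),\xi^2\}_{F_3}.$$
Now $\xi^2$ is a nonsquare unit of $F_3$. The norm is $\prod\xi(w_i-w_j)$, taken over $\xi_i=\xi$ and $\xi_j=-\xi$, and its valuation is that of $R(y)$. This completes the proof.
\end{proof}

\subsection{Functions supported on split elements}
Let $I$ be the Iwahori subgroup, and let $\lambda\in{\bf Z}^r$ be strictly decreasing. Put
$$\theta_\lambda=|D(p^\lambda)|^{-1/2}\text{vol}(I)^{-1}1_{Ip^\lambda I}.$$
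Define $\widetilde\theta_\lambda$ in the same way from $\kappa(I){\bf s}(p^{n\lambda})\kappa(I)$. These are the regular functions of \cite{F-K}.

Every element of $Ip^\lambda I$ is $I$-conjugate to an element $x$ of $p^\lambda T_0(\cO)$. For such $x$, we have $g^{-1}xg\in Ip^\lambda I$ if and only if $g\in T_0I$. So $F_{\theta_\lambda}(\delta)$ and $F_{\widetilde\theta_\lambda}(\delta^*)$ both equal $\text{vol}(T_0(\cO))^{-1}$ when $\delta$ is conjugate into $p^\lambda T_0(\cO)$, and both vanish otherwise. Thus $\widetilde\theta_\lambda$ matches $\theta_\lambda$.

\begin{lemma}\label{iwahori}
Let $\pi$ be an irreducible representation of $G$ or of $\wG$. The trace of $\theta_\lambda$, respectively $\widetilde\theta_\lambda$, is a finite sum $\sum_zm(\pi,z)z^\lambda$ over $z\in({\bf C}^*)^r$. Suppose that $|z_1|\ge\cdots\ge|z_r|$. If $\pi$ is unramified with parameter $\text{\rm diag}(z)$, then $m(\pi,z)$ is the order of the stabilizer of $z$ in $S_r$. Otherwise $m(\pi,z)=0$.
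\end{lemma}
\begin{proof}
On both groups the Iwahori--Hecke algebra is an affine Hecke algebra of type $A_{r-1}$ with parameter $q$, and our functions are Bernstein elements. For the cover see \cite{Sa} and \cite{G-G-K}. There the lattice is generated by $n{\bf Z}^r$ and a Weyl invariant vector. So $m(\pi,z)$ is the multiplicity in $\pi^I$ of the weights lying over $z$.

Let $X$ be the principal series module generated by such a weight. It has dimension $r!$, its weights form one Weyl orbit, and it has exactly one spherical composition factor. By Kato's criterion \cite{Kat}, $X$ is generated by its spherical vector if two conditions hold: $qz_i\ne z_j$ for $i<j$, and the stabilizer of the weight is generated by the reflections $(i\,j)$ with $z_i=z_j$. Both hold here. A simple module containing the weight is a quotient of $X$, and is therefore spherical. So all occurrences of the weight in $X$ lie in the spherical factor.
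\end{proof}

Let $N$ be prime to $n$. Denote by $(\wf_\lambda,f_\lambda)$ a regular pair for the characteristic function of the classes which meet $p^\lambda T_0(\cO)^N$.

\begin{lemma}\label{nonzero}
Let $\pi$ be an irreducible unramified representation of $G$ or of $\wG$, and let $\lambda$ be strictly decreasing. For some $1\le j\le r!$, the trace of $f_{j\lambda}$, respectively $\wf_{j\lambda}$, is nonzero.
\end{lemma}
\begin{proof}
By Casselman's formula (see \cite{F-K} for covers), the normalized character on these classes is the character of the Jacquet module. By \eqref{weyl} the trace is therefore $\sum m_z(z^\lambda)^j$. Here $z$ runs over permutations of the parameter, and the $m_z\ge0$ are independent of $j$ and not all zero. Collect equal values of $z^\lambda$ and use the Vandermonde determinant.
\end{proof}

\subsection{The archimedean places}
Here $F$ is ${\bf R}$ or ${\bf C}$, or a product of such fields. Real places occur only for $n=2$, where the lifting of characters is studied in \cite{A-H}. Let $\nu(\Pi)$ be the infinitesimal character of $\Pi$, and let $\nu(\pi)$ be $n$ times that of $\pi$. For a multiplier $\alpha$ and a $K$-finite $f$, Arthur's function $f_\alpha$ is defined by $\Pi(f_\alpha)=\widehat\alpha(\nu(\Pi))\Pi(f)$. We define $\wf_\alpha$ by the same formula, using $\nu(\pi)$; see \cite[III]{Li}. Multipliers commute with twisting by the sign of the determinant, so they preserve support in $\wG^\flat$.

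A \emph{standard} representation is one induced from an essentially square integrable representation $\sigma$ of a Levi subgroup $M$. Let $D_j$, $j\ge1$, be the discrete series of $GL_2({\bf R})$ of lowest weight $j+1$.

\begin{lemma}\label{arch}
Every $K$-finite $\wf$ matches some $K$-finite $f$, and then $\wf_\alpha$ matches $f_\alpha$ for every multiplier $\alpha$.
\end{lemma}
\begin{proof}
For $\Pi$ standard, put
$$\ell_\Pi(\wf)=\sum_T|W_T|^{-1}\int_T|D(\delta)|^{1/2}\Theta_\Pi(\delta)F_{\wf}(\delta^*)d\delta.$$
We claim that $\ell_\Pi$ is a multiple of the character of a representation induced from $\widetilde M$, with infinitesimal character $\nu(\Pi)/n$. By parabolic descent and Lemma \ref{norm}(a), it is enough to examine $\Phi_\sigma$, block by block, as a function of $\delta^*$. It vanishes unless the central character of every block is trivial on $\mu_n$. A character of $GL_1$ which is trivial on $\mu_n$ is a character of $\delta^n$. This settles the complex case.

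In the real case there remain the blocks $D_j$ with $j$ odd, and we may remove the positive scalars. Let $\delta$ be the rotation by $\phi/2$, with $0<\phi<\pi$. Then $u(\delta)=1$, the element $\delta^*$ is the lifted rotation by $\phi$, and $\Phi_{D_j}(\delta)=-4\sin(j\phi/2)$. At $\delta^*=\exp\text{diag}(x,-x)$ its value is $4e^{-j|x|/2}$. Hyperbolic classes of negative trace are not squares. These are the values of twice the normalized character of the sum of the two discrete series of $\widetilde{SL}_2({\bf R})$ with Harish-Chandra parameters $\pm j/2$.

All the $\delta^*$ lie over the identity component of $M$, where the blocks commute. So $\Phi_\sigma$ is proportional to a character of this subgroup of $\widetilde M$. It is invariant under $\widetilde M$, so its extension by zero is proportional to the induced character. This proves the claim.

Twisting a block of $\sigma$ by $|\det|^s$ twists this representation by $|\det|^{s/n}$. Hence $\Pi\mapsto\ell_\Pi(\wf)$ vanishes outside finitely many families of standard representations, and is a Paley--Wiener function on each family. By \cite{C-D} it equals $\tr\Pi(f)$ for some $K$-finite $f$.

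Finally, $\wf$ matches $f$ if and only if $\tr\Pi(f)=\ell_\Pi(\wf)$ for all standard $\Pi$. One direction is the Weyl integration formula. For the other, use induction on the torus, starting from the split one. The character $\Theta_\Pi$ is supported on the tori of $M$. On the elliptic torus of $M$, the normalized characters of the $\sigma$ are products of characters and sines, and they form a complete system. Both assertions follow.
\end{proof}

\subsection{Speh representations}
We now decide when $\Phi_\Pi\ne0$. The use of Tadi\'c's formula for this purpose follows \cite{Ba}. Let $F$ again be any local field of characteristic zero. Let $\Delta(\sigma,k)$ be the Langlands quotient of $\sigma|\det|^{(k-1)/2}\times\cdots\times\sigma|\det|^{(1-k)/2}$. If $\sigma_1\times\cdots\times\sigma_h$ is a local component of a cuspidal $\tau$, the corresponding component of $\Delta(\tau,k)$ is $\Pi=\Delta(\sigma_1,k)\times\cdots\times\Delta(\sigma_h,k)$.

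\begin{lemma}\label{speh}
Let $k$ divide $n$. Then $\Phi_\Pi\ne0$ if and only if every $k(\sigma_i)$ divides $k$.
\end{lemma}
\begin{proof}
Call a standard representation \emph{good} if every block has central character trivial on $\mu_n$. If it is not good, then $\Phi=0$, by the formula for induced characters and summation over the $n$-torsion of the center of $M$.

The functions $\Phi$ of good representations are linearly independent. Indeed, in a linear relation take a maximal $M$ and restrict to its elliptic tori. There $T[n]$ is central in $M$, so $\Phi$ is a multiple of the normalized character, and the orthogonality relations apply.

The sum of the Grothendieck groups of all the $GL_m(F)$ is a polynomial ring in the essentially square integrable representations. We have shown that $\Phi_\Pi\ne0$ if and only if $\Pi$ is nonzero modulo the generators which are not good. This quotient is a domain, so we may assume that $\Pi=\Delta(\sigma,k)$. We must decide when its expansion contains a good term.

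Let $F$ be nonarchimedean. Let $\sigma$ correspond to a segment of length $l$ in twists of $\rho$, and let $e$ be the order of the central character of $\rho$ on $\mu_n$. By \cite{T} and \cite{C-R}, $\Pi$ is an alternating sum of distinct standard representations indexed by $w\in S_k$. The segments of the term $w$ have lengths $l+w(i)-i$, and the term is omitted if one of these is negative. So the term is good when
\begin{equation}\label{cong}
l+w(i)-i\equiv0\pmod e\qquad(1\le i\le k).
\end{equation}
For $F={\bf C}$, the Weyl character formula gives the same condition, with no omitted terms. There $e=n$, and $l$ is the weight of $\sigma$ on the unit circle.

If $e\mid l$, take $w=1$. If $e\mid k$, then \eqref{cong} has a solution which preserves consecutive blocks of $e$ integers. Its lengths exceed $-e$ and are therefore nonnegative. If $e\nmid k$, the residues modulo $e$ which occur most often in $\{1,\ldots,k\}$ form a proper interval. By \eqref{cong} this interval is invariant under translation by $l$, so $e\mid l$. Thus a good term exists if and only if $k(\sigma)\mid k$.

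For $F={\bf R}$ we have $k\le2$, and only the case where $k=2$ and $\sigma$ is not good needs an argument. Up to a twist, the second term in the expansion of $\Delta(\sigma,2)$ is $-D_1$ if $\sigma$ is a character. It is $-D_{j+1}\times D_{j-1}$ if $\sigma=D_j$ with $j$ even \cite{C-R}. Both are good.
\end{proof}

\section{The trace identity}\label{trace}
We return to the number field $F$. Fix a prime $N>\max(r!,n)$. Let $S$ be large, and let $v_0\notin S$. By the Grunwald--Wang theorem there is a Hecke character $\eta$ of order $N$ which is trivial at all $v\in S$, and is unramified and nontrivial at $v_0$. Let $\Psi$ be the group it generates, and define $N_v$ as in Section \ref{eis}. Let $U$ be the set where $\eta$ ramifies, and put $S'=S\cup U\cup\{v_0\}$.

A pair $(\wf,f)$ of adelic test functions is \emph{admissible} if its components are as follows.
\begin{itemize}
\item At $S$ they are matching $K$-finite functions, with $\wf_v$ supported in $\wG^\flat$.
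\item At $U$ they are pairs $(\wf_\lambda,f_\lambda)$ with $\lambda\equiv0\bmod N$.
\item At $v_0$ they are a pair $(\wf_\lambda,f_\lambda)$ with $\lambda\equiv j(1,\ldots,1,1-r)\bmod N$ and $N\nmid j$.
\item Outside $S'$ they are $\widetilde1_K$ and $1_K$.
\end{itemize}
At $v_0$ the sum of all the $\lambda_i$ is divisible by $N$, but no proper nonempty subsum is. Also, $\eta_v\circ\det$ is trivial on the supports at every $v$.

Let $J$ be the noninvariant trace formula for $G(F)A\backslash G(\A)$ or for its cover. We refer to \cite{A} and \cite{Li}. Its discrete part is $\sum a(\pi)\tr\pi(f)$, and this sum is finite when $\nu(\pi)$ is fixed. The coefficient $a(\pi)$ is the multiplicity of $\pi$ in the discrete spectrum, plus a contribution from representations induced from discrete representations of proper Levi subgroups which are fixed by a regular Weyl element.

On the linear group, unitary induction is irreducible. Hence $a(\Pi)\ne0$ implies that $\Pi$ is an isobaric sum
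\begin{equation}\label{shape}
\Delta(\tau,k)\boxplus\cdots\boxplus\Delta(\tau,k)\qquad(l\ge1\text{ terms}),
\end{equation}
and $a(\Pi)=1$ when $l=1$.

\begin{proposition}\label{ident}
Fix an infinitesimal character $\nu$ and a semisimple class $b_v$ in $GL_r({\bf C})$ for each $v\notin S'$. For every admissible pair,
\begin{equation}\label{tf}
\sum_\pi a(\pi)\tr\pi(\wf)=\sum_\Pi a(\Pi)\tr\Pi(f).
\end{equation}
Each sum is over the representations which have the given $\nu$, are unramified outside $S'$, and satisfy $t_v^{N_v}=b_v$ for all $v\notin S'$.
\end{proposition}
\begin{proof}
In the first two steps we allow, at finitely many $v\notin S'$, the pairs $(\widetilde\theta_\lambda,\theta_\lambda)$ with $\lambda\in N_v{\bf Z}^r$.

\emph{Step 1: we have $J(\wf)=J(f)$.} Consider a rational class whose characteristic polynomial has a proper monic factor over $F$. Let $\beta\in F^*$ be the product of the roots of this factor. The truncated kernel of the class involves only values of the test function at adelic elements which have this characteristic polynomial at every finite place. Suppose that one of these values is nonzero. The conditions on the supports give $\eta_v(\beta)=1$ for all $v\ne v_0$, and $\eta_{v_0}(\beta)\ne1$. This holds on both groups, since $N$ is prime to $n$. It contradicts $\eta(F^*)=1$. So only regular elliptic classes contribute.

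Let $\gamma$ be such a class on the cover, and put $E=F[\gamma]$. If $\gamma$ meets the support, then $\det\gamma\in Y_S$, so $\det\gamma\in F^{*n}$ by \eqref{kummer}. Its contribution vanishes unless $\gamma$ commutes with the adelic centralizer. By \eqref{comm}, $\gamma$ is then an $n$-th power at every place of $E$. Since $\mu_n\subset E$, we have $\gamma=\delta^n$ with $\delta\in E^*$. There are $n$ choices of $\delta$, and no two are conjugate because $\gamma$ is regular. On the linear group, every contributing $\delta$ is $n$-regular by the condition at $v_0$.

By Lemma \ref{norm}(c) and the product formula, the terms of $\delta$ and $\delta^n$ are
$$\text{vol}(E^*A\backslash\A_E^*)\int_A\prod_vF_{f_v}(a\delta)da\qquad\text{and}\qquad\text{vol}(E^*A\backslash\A_E^*)\int_A\prod_vF_{\wf_v}(a\delta^*)da.$$
Since $(a\delta)^*=a^n\delta^*$ and the functions match at every place, the first term is $1/n$ times the second. Summing over $\delta$ proves the claim. There is no restriction on the support at infinity other than $\wG^\flat$. So by Lemma \ref{arch} we also have $J(\wf_\alpha)=J(f_\alpha)$ for all multipliers $\alpha$.

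\emph{Step 2: separation of the discrete part.} This is the argument of \cite[Chapter 2, Section 15]{A-C}. Write the spectral side as $J_{\le R}+J_{>R}$, according to the norm of the imaginary part of the infinitesimal character of the cuspidal datum. We use two facts, due to Arthur \cite[Sections 4 and 6]{A} and extended to covers in \cite[III, IV]{Li}. Fix the test function. First,
$$J_{\le R}(f_\alpha)=\sum_\pi a(\pi)\widehat\alpha(\nu(\pi))\tr\pi(f)+\sum_j\int_{V_j}\widehat\alpha(\nu_j+iy)h_j(y)dy.$$
The sums are finite, the $V_j$ are nonzero real vector spaces, and the $h_j$ are integrable and independent of $\alpha$. Second, there is a constant $C$ such that for $\alpha$ supported in a ball of radius $B$,
$$|J_{>R}(f_\alpha)|\le Ce^{CB}\sup|\widehat\alpha(\nu')|.$$
The supremum is over Hermitian infinitesimal characters $\nu'$ with $\|\text{Re}\,\nu'\|\le C$ and $\|\text{Im}\,\nu'\|\ge R$.

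By the cited section of \cite{A-C}, there is a smooth $\alpha$ such that $0\le\widehat\alpha\le1$ on the relevant Hermitian infinitesimal characters, with value one exactly on the Weyl orbit of $\nu$. Let $B$ be the radius of its support. Choose $R$ so large that the supremum is less than $e^{-CB}$ for both groups.

Now replace $\alpha$ by its $m$-th convolution power, and let $m\to\infty$. The terms $J_{>R}$ tend to zero. So do the integrals, by dominated convergence. We obtain \eqref{tf}, with the sums taken over all representations which have the given $\nu$.

\emph{Step 3: separation of the parameters.} Fix an admissible pair. Only finitely many representations contribute to the identity of Step 2. So there is a finite set $Q$, disjoint from $S'$, such that any of them with $t_v^{N_v}=b_v$ on $Q$ satisfies this relation for all $v\notin S'$.

Apply Step 2 with $(\widetilde\theta_{N_v\mu_v},\theta_{N_v\mu_v})$ at the places $v\in Q$. The level does not depend on the $\mu_v$. So both sides are fixed finite sums of exponential functions of the strictly decreasing $\mu_v\in{\bf Z}^r$, and we may equate coefficients. Let $y_v$ be the vector of eigenvalues of $b_v$, in order of decreasing absolute value, and take the coefficient of $\prod y_v^{\mu_v}$.

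By Lemma \ref{iwahori}, a representation contributes to this coefficient only if it is unramified on $Q$ with $t_v^{N_v}=b_v$ there. In that case, on either group, its factor at $v$ is the order of the stabilizer of $y_v$ in $S_r$. Dividing by these orders gives \eqref{tf}.
\end{proof}

\section{Proof of the main theorems}
We will use the following consequence of the Jacquet--Shalika theorem \cite{J-S}. If isobaric representations $\Pi$ and $\Pi'$ satisfy $t_v(\Pi)^{N_v}=t_v(\Pi')^{N_v}$ for almost all $v$, then
\begin{equation}\label{js}
\boxplus_{\psi\in\Psi}\ \Pi\otimes\psi=\boxplus_{\psi\in\Psi}\ \Pi'\otimes\psi,
\end{equation}
since the two sides have the same parameters almost everywhere. If both have the form \eqref{shape}, it follows that $\Pi'=\Pi\otimes\psi$ for some $\psi\in\Psi$. We also recall from \cite{J-S} that the rightmost pole of $L^S(s,\Delta(\tau,k)\times\overline{\Delta(\tau,k')})$ is at $s=(k+k')/2$. This pole is simple, and the Euler product converges absolutely to its right.

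\subsection{Existence of the lift}
Let $\pi$ be cuspidal. Choose a large $S$ outside which $\pi$ is unramified, and choose $\eta$ as in Section \ref{trace}. There is an admissible pair with $\tr\pi(\wf)\ne0$. At $S$ this follows from $\Phi_{\pi_v}\ne0$, using regular pairs and Lemma \ref{arch}. At $U$ and $v_0$ it follows from Lemma \ref{nonzero}, since $N>r!$.

Apply Proposition \ref{ident} with $\nu=\nu(\pi)$ and $b_v=t_v(\pi)^{N_v}$. By Proposition \ref{rigid} and Corollary \ref{mult}, the representations on the left side are cuspidal, have coefficient one, and are twists $\pi\otimes\chi$ with $\chi^n\in\Psi$. At each place of $S'$, such a $\chi$ is trivial on the support of $\wf$. So the left side is a positive multiple of $\tr\pi(\wf)$.

The right side is therefore not empty. By \eqref{js} it consists of twists, by elements of $\Psi$, of one representation $\Pi$ of the form \eqref{shape}. These twists all have the same trace on $f$. Hence
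\begin{equation}\label{one}
\tr\pi(\wf)=C\tr\Pi(f)
\end{equation}
for all admissible pairs, with a constant $C\ne0$.

Let $\omega$ be the Hecke character obtained by evaluating the central character of $\pi$ on the scalars ${\bf s}(a^n)$. Then $\omega_v(p)=\det t_v(\pi)$ for $v\notin S$. By \eqref{js} for $GL_1$, the central character of $\Pi$ lies in $\omega\Psi$. Since $N\nmid r$, we may twist $\Pi$ so that it equals $\omega$.

With this normalization, $\Pi$ does not depend on $S$ and $\eta$. Indeed, let $\Pi'$ come from another choice, with group $\Psi'$. The isobaric sums of the twists of $\Pi$ and of $\Pi'$ by $\Psi\Psi'$ both have parameters $\bigoplus_{\psi\in\Psi\Psi'}\psi_v(p)t_v(\pi)$ almost everywhere. So $\Pi'=\Pi\otimes\psi$ with $\psi^N=1$. The central characters give $\psi^r=1$, and hence $\psi=1$.

Let $v\nmid n$ be a finite place where $\pi$ is unramified. We can choose $S$ and $v_0$ to avoid $v$, and $\eta$ to be trivial at $v$. Then $N_v=1$, so $\Pi_v$ is unramified and $t_v(\Pi)=t_v(\pi)$.

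Next let $v$ be any place, and choose $S$ to contain it. Varying only the pair at $v$ in \eqref{one}, and using \eqref{weyl}, we obtain $\Phi_{\pi_v}=a_v\Phi_{\Pi_v}$ with $a_v\ne0$.

It remains to show that $l=1$ in \eqref{shape}. The function $L(s)=L^S(s,\pi\times\overline\pi)=L^S(s,\Pi\times\overline\Pi)$ has a pole of order $l^2$ at $s=k$, and is finite and nonzero at $k+1$. By Proposition \ref{const}, $l=1$.

This proves Theorem \ref{main}(b), uniqueness being a consequence of \cite{J-S}. Parts (a) and (c) follow from Corollary \ref{mult}.

\subsection{The image}
Fix a cuspidal representation $\tau$ of $GL_m(\A)$. There is at most one $k$ such that $\Delta(\tau,k)$ is the lift of a cuspidal representation. Indeed, if $\rho$ and $\rho'$ lift to $\Delta(\tau,k)$ and $\Delta(\tau,k')$, then $L^S(s,\rho\times\overline{\rho'})$ has a pole at $(k+k')/2$. Proposition \ref{const} then gives $mk=mk'$.

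Now put $\Pi=\Delta(\tau,k(\tau))$ and $r=mk(\tau)$. By Lemma \ref{speh}, $\Phi_{\Pi_v}\ne0$ for all $v$. Choose a large $S$ outside which $\Pi$ is unramified, and choose $\eta$. By \eqref{weyl} and Lemmas \ref{nonzero} and \ref{arch}, there is an admissible pair with $\tr\Pi(f)\ne0$.

Apply Proposition \ref{ident} with $\nu=\nu(\Pi)$ and $b_v=t_v(\Pi)^{N_v}$. By \eqref{js} the right side is $N\tr\Pi(f)\ne0$. So some $\pi'$ occurs on the left. Write its parameters as in \eqref{support}, and let $\Sh(\rho_i)=\Delta(\tau_i,k_i)$.

Apply \eqref{js} to $\Pi$ and to the isobaric sum of the $\Delta(\tau_i,k_i)|\det|^{z_i}$. We find that $\tau_i=\tau\otimes\psi_i$ with $\psi_i\in\Psi$, and that $\sum k_i=k(\tau)$. Each $\psi_i$ is an $n$-th power in $\Psi$, so a twist of $\rho_i$ lifts to $\Delta(\tau,k_i)$. Hence all the $k_i$ are equal to one number $k$, which divides $k(\tau)$, and $\Delta(\tau,k)$ is a lift.

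By \eqref{charid}, $\Phi_{\Delta(\tau,k)_v}\ne0$ for all $v$. Since $k$ divides $n$, Lemma \ref{speh} shows that $k(\tau)$ divides $k$. So $k=k(\tau)$, and Theorem \ref{main}(d) is proved.

\subsection{The $L$ functions}
By Theorem \ref{main}(b),
$$L^S(s,\pi)=\prod_{j=1}^kL^S\Big(s+\frac{k+1}{2}-j,\tau\Big).$$
By the theorem of Godement and Jacquet, the factors and their completions are entire unless $m=1$ and $\tau=|\cdot|^{it}$. In that case $k(\tau)=1$, so $r=1$. Boundedness in vertical strips and the functional equation come from the same theorem. This proves Theorem \ref{lfun}(a).

In the same way, the functions in (b) and (c) are products of shifts of a Rankin--Selberg function $L^S(s,\tau\times\overline{\tau'})$, where in (c) we write $\Sh(\pi')=\Delta(\tau',k')$. This function is entire unless $\tau'=\tau\otimes|\det|^{it}$; see the appendix of \cite{M-W1}. That proves (b). In the exceptional case of (c) we have $k'=k(\tau')=k(\tau)=k$, and Theorem \ref{main}(c) finishes the proof.

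\begin{thebibliography}{G-G-K}
\bibitem[A-H]{A-H} J. Adams and J.-S. Huang, Kazhdan--Patterson lifting for $GL(n,{\bf R})$, Duke Math. J. 89 (1997).
\bibitem[A]{A} J. Arthur, The invariant trace formula II. Global theory, J. Amer. Math. Soc. 1 (1988).
\bibitem[A-C]{A-C} J. Arthur and L. Clozel, Simple algebras, base change, and the advanced theory of the trace formula, Ann. of Math. Studies 120 (1989).
\bibitem[Ba]{Ba} A. I. Badulescu, Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations, Invent. Math. 172 (2008).
\bibitem[B-L-S]{B-L-S} W. Banks, J. Levy and M. Sepanski, Block-compatible metaplectic cocycles, J. Reine Angew. Math. 507 (1999).
\bibitem[B-F]{B-F} D. Bump and S. Friedberg, Metaplectic generating functions and Shimura integrals, Proc. Sympos. Pure Math. 66, Part 2 (1999).
\bibitem[C-R]{C-R} G. Chenevier and D. Renard, Characters of Speh representations and Lewis Caroll identity, Represent. Theory 12 (2008).
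\bibitem[C-D]{C-D} L. Clozel and P. Delorme, Le th\'eor\`eme de Paley--Wiener invariant pour les groupes de Lie r\'eductifs I, II, Invent. Math. 77 (1984); Ann. Sci. \'Ecole Norm. Sup. 23 (1990).
\bibitem[F1]{F1} Y. Flicker, Automorphic forms on covering groups of $GL(2)$, Invent. Math. 57 (1980).
\bibitem[F2]{F2} Y. Flicker, Regular trace formula and base change for $GL(n)$, Ann. Inst. Fourier 40 (1990).
\bibitem[F-K]{F-K} Y. Flicker and D. Kazhdan, Metaplectic correspondence, Publ. Math. IH\'ES 64 (1986).
\bibitem[F-O]{F-O} S. Friedberg and O. Offen, On the cubic Shimura lift to $PGL(3)$: Hecke correspondences, arXiv:2507.06963.
\bibitem[Ga]{Ga} F. Gao, The Langlands--Shahidi $L$-functions for Brylinski--Deligne extensions, Amer. J. Math. 140 (2018).
\bibitem[G-G-K]{G-G-K} F. Gao, N. Gurevich and E. Karasiewicz, Genuine pro-$p$ Iwahori--Hecke algebras, Gelfand--Graev representations, and some applications, J. Eur. Math. Soc.
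\bibitem[G1]{G1} D. Ginzburg, Generating functions on covering groups, arXiv:1603.05784.
\bibitem[G2]{G2} D. Ginzburg, Tensor product $L$-functions on metaplectic covering groups of $GL_r$, arXiv:1908.07720.
\bibitem[Ha]{Ha} T. Hales, On the fundamental lemma for standard endoscopy: reduction to unit elements, Canad. J. Math. 47 (1995).
\bibitem[H-H]{H-H} G. Henniart and R. Herb, Automorphic induction for $GL(n)$ (over local nonarchimedean fields), Duke Math. J. 78 (1995).
\bibitem[J-S]{J-S} H. Jacquet and J. Shalika, On Euler products and the classification of automorphic representations I, II, Amer. J. Math. 103 (1981).
\bibitem[Kap]{Kap} E. Kaplan, Rankin--Selberg integrals and $L$-functions for covering groups of general linear groups, Int. Math. Res. Not. (2023).
\bibitem[Kat]{Kat} S. Kato, Irreducibility of principal series representations for Hecke algebras of affine type, J. Fac. Sci. Univ. Tokyo 28 (1982).
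\bibitem[K-P1]{K-P1} D. Kazhdan and S. J. Patterson, Metaplectic forms, Publ. Math. IH\'ES 59 (1984).
\bibitem[K-P2]{K-P2} D. Kazhdan and S. J. Patterson, Towards a generalized Shimura correspondence, Adv. Math. 60 (1986).
\bibitem[Li]{Li} W.-W. Li, La formule des traces pour les rev\^etements de groupes r\'eductifs connexes I--IV, arXiv:1004.4011, 1107.1865, 1107.2220, 1209.4156.
\bibitem[Me]{Me} P. Mezo, Comparisons of general linear groups and their metaplectic coverings II, Represent. Theory 5 (2001).
\bibitem[M-W1]{M-W1} C. M\oe glin and J.-L. Waldspurger, Le spectre r\'esiduel de $GL(n)$, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem[M-W2]{M-W2} C. M\oe glin and J.-L. Waldspurger, Spectral decomposition and Eisenstein series, Cambridge Tracts in Math. 113 (1995).
\bibitem[Sa]{Sa} G. Savin, Local Shimura correspondence, Math. Ann. 280 (1988).
\bibitem[T]{T} M. Tadi\'c, On characters of irreducible unitary representations of general linear groups, Abh. Math. Sem. Univ. Hamburg 65 (1995).
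\bibitem[W]{W} J.-L. Waldspurger, Sur les int\'egrales orbitales tordues pour les groupes lin\'eaires: un lemme fondamental, Canad. J. Math. 43 (1991).
\bibitem[Z]{Z} J. Zou, Local metaplectic correspondence and applications, arXiv:2209.05852.
\end{thebibliography}

\end{document}
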